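\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\arabic*$^\circ$.}

\newcommand{\D}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Stab}{Stab}
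\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\Disc}{Disc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Stability conditions for Dynkin quivers over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spaces of stability conditions of a Dynkin quiver $Q$, and of its
Calabi-Yau-$N$ Ginzburg algebras, when vector spaces are replaced by coherent sheaves
on a product $X$ of $m$ curves of positive genus.
They are contractible of dimension $2^m|Q_0|$, and in the Calabi-Yau case the braid group acts freely.
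This extends theorems of Qiu and Qiu-Woolf, where $X$ is a point.
The result comes from a formula that holds for the perfect derived category $\D$ of any proper dg algebra:
the space of stability conditions of $\D$ over $X$ is biholomorphic to the space of
closed multi-affine polydiscs in $\Stab(\D)$.
For one curve, of any positive genus, this is the open unit ball bundle of Bridgeland's norm
on the tangent bundle of $\Stab(\D)$.

\medskip\noindent
{\it Key words:} space of stability conditions, Dynkin quivers, quiver sheaves,
Calabi-Yau categories, support property
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overall}
Bridgeland \cite{B} attached a complex manifold $\Stab(\D)$ to a triangulated category $\D$.
Its local structure is linear, but its global shape is known in few cases.
Dynkin quivers are among them.
For such a quiver $Q$, Qiu \cite{Q} proved that the stability space of the bounded derived category $\D(Q)$
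is simply connected.
He obtained the same for the principal component of the Calabi-Yau-$N$ category $\D(\Gamma_NQ)$,
provided that the braid group acts faithfully.
Qiu-Woolf \cite{QW} removed the proviso and showed that these spaces are contractible.
Both proofs use finiteness: every heart has finite length and finitely many torsion pairs.

We study representations of $Q$ in coherent sheaves on a product $X$ of curves of positive genus.
The finiteness is then lost, already for one curve.
For type $A_1$ over a curve, the space is the product of $\CC$ and a disc (Macr\`i \cite{M}).
For type $A_2$ one gets holomorphic triples, where Mart\'inez-Romero, Rinc\'on-Hidalgo and R\"uffer \cite{MRR}
proved that the space is connected of dimension four.
We will treat all Dynkin types, all $N$ and any number of curves.
In fact, we compute the stability space over $X$, as a complex manifold, from the one over a point,
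and this step works for every proper dg algebra.

The closest earlier work concerns varieties.
Liu \cite{Liu} constructed stability conditions on the product of a variety with a curve.
Building on Fu-Li-Zhao \cite{FLZ}, Li-Macr\`i-Perry-Stellari-Zhao \cite{LMPSZ} showed that a stability condition
on a variety over a curve of positive genus restricts to the fibres,
and is determined by these restrictions and its central charge.
They asked which data occur for products of curves.
Dutta-Vilches \cite{DV} proved contractibility for smoothly fibred surfaces over such a curve,
and in \cite[\S~5]{HR} families of stability conditions are lifted to products with curves.

Our main tool is a sharp description of Bridgeland's norm:
the norm of a tangent vector is the inverse of the radius of the largest affine disc in its direction.
Hence a continuous map of stability spaces that is complex linear on central charges cannot increase norms.
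This turns the mere existence of product stability conditions into an optimal support inequality.

\subsection{Contents}
Notation and the results that we quote are in \S~\ref{sec:pre}.
There we define the category $\D_X$ obtained from $\D$ by taking coefficients in $X$.

In \S~\ref{sec:discs}, we bound the mass of an object along a disc (Proposition~\ref{pp:mass})
and deduce the description of the norm (Theorem~\ref{thm:radius}).

In \S~\ref{sec:res}, we show (Proposition~\ref{pp:res}) that, for a curve $C$ of positive genus,
every stability condition on $\D_C$ restricts to one on $\D$.

In \S~\ref{sec:prod}, we construct product stability conditions over every point of $\Stab(\D)$
(Theorem~\ref{thm:prod}) and prove that exterior products are semistable (Proposition~\ref{pp:box}).

In \S~\ref{sec:formula}, we prove (Theorem~\ref{thm:ball}) the biholomorphism
\[
 \Stab(\D_C)\;\cong\;
 \Big\{(\tau,W)\ \Big|\ \tau\in\Stab(\D),\ \sup_{F\ \tau\text{-stable}}\frac{|W(F)|}{|Z_\tau(F)|}<1\Big\},
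\]
where $W$ runs over the tangent space at $\tau$.
We then extend it to products of curves (Theorem~\ref{thm:poly}).

In \S~\ref{sec:Dynkin}, we combine this with \cite{QW} to obtain contractibility,
and freeness of the braid group action, for Dynkin quivers over products of curves of positive genus
(Theorem~\ref{thm:main}).
The formula above fails for $\PP^1$, and we do not determine the topology in that case.

\section{Preliminaries}\label{sec:pre}
The field $\kk$ is algebraically closed of characteristic zero.
Curves are smooth, projective and connected, and points are closed.
We write $\HH$ for the open upper half-plane and $\DD$ for the open unit disc.

\subsection{Stability conditions}
Let $\D$ be a triangulated category and $v\colon\K(\D)\to\Lambda$ a surjection onto a lattice of finite rank.
Stability conditions $\sigma=(Z_\sigma,\cP_\sigma)$ are those of \cite{B}, with $Z_\sigma\in\Hom(\Lambda,\CC)$.
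We require the support property: $|Z_\sigma(E)|\ge c\|v(E)\|$ for some $c>0$ and all semistable $E$.
Equivalently, there is a \emph{support form}, that is, a quadratic form on $\Lambda_\RR$
which is negative definite on $\ker Z_\sigma$ and non-negative on the classes of semistable objects.

If $E\ne0$ has Harder-Narasimhan (HN) factors $A_j$ of phases $\varphi_j$,
then $\varphi^\pm_\sigma(E)$ are the largest and smallest $\varphi_j$,
and $m_\sigma(E)=\sum|Z_\sigma(A_j)|$ is the mass. These are continuous in $\sigma$.
Put
\[
 d(\sigma,\sigma')=\sup_{E\neq0}|\varphi^\pm_\sigma(E)-\varphi^\pm_{\sigma'}(E)|,\qquad
 \|V\|_\sigma=\sup_{E\ \sigma\text{-semistable}}\frac{|V(E)|}{|Z_\sigma(E)|}
\]
for $V\in\Hom(\Lambda,\CC)$.
The second supremum is finite and may be taken over stable objects.
Note that $|V(E)|\le\|V\|_\sigma\,m_\sigma(E)$ for every $E$.
The topology of $\Stab(\D)$ is given by $d$ and the central charge.

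\begin{theorem}[{\cite{B}, \cite[Proposition~A.5]{BMS}, \cite[Theorem~1.2]{Ba}}]\label{thm:def}
The map $\sigma\mapsto Z_\sigma$ is a local homeomorphism $\Stab(\D)\to\Hom(\Lambda,\CC)$.
Let $q$ be a support form for $\sigma$, and let $U$ be the component of $Z_\sigma$ in the set of central charges
on whose kernel $q$ is negative definite.
Then the component of $\sigma$ in the preimage of $U$ is a covering space of $U$,
and $q$ is a support form for all its points.
\end{theorem}

In particular, the constant $c$ can be chosen locally uniformly.
A \emph{lift} of a family of central charges is a continuous family of stability conditions with these central charges.
As for any local homeomorphism of Hausdorff manifolds,
a lift of a connected family is determined by one of its members.
Moreover, if every path in a continuous family lifts, from starting points that vary continuously,
then the lifts vary continuously.

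\begin{lemma}[{\cite[Proposition~4.2]{CP}, \cite[\S~2.2]{LMPSZ}}]\label{lem:equal}
If $Z_\sigma=Z_{\sigma'}$ and $\cP_\sigma(0,1]\subset\cP_{\sigma'}(-1,2]$, then $\sigma=\sigma'$.
\end{lemma}

For $\theta\in\RR$, let
\begin{equation}\label{eq:h}
 h_\theta(E)=\sum_{\theta<\varphi_j<\theta+1}|Z_\sigma(A_j)|\,\sin\pi(\varphi_j-\theta).
\end{equation}
This is the value of $\Im(e^{-\ii\pi\theta}Z_\sigma)$ on the zeroth cohomology of $E$
for the heart $\cP_\sigma(\theta,\theta+1]$.
That function is additive and non-negative on the heart, so $h_\theta(E)\le h_\theta(A)+h_\theta(B)$
for every triangle $A\to E\to B$.
Since $m_\sigma=\frac\pi2\int h_\theta\,d\theta$, the mass satisfies the same triangle inequality (cf.\ \cite{I}).

\subsection{Categories with coefficients}\label{sec:coef}
Except in \S~\ref{sec:discs}, we assume that $\D=\per R$ for a dg algebra $R$ that is \emph{proper},
i.e.\ has finite dimensional total cohomology.
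For a smooth projective variety $X$, let $\widetilde\D_X$ be the derived category of
quasi-coherent $R\otimes\cO_X$-modules.
Let $\D_X$ be its thick subcategory generated by the objects $F\boxtimes G$ with $F\in\D$ and $G\in\D^b(X)$.
If $G$ generates $\D^b(X)$, then $\D_X=\per(R\otimes\REnd G)$.
So the construction can be iterated, and $(\D_X)_Y=\D_{X\times Y}$.

We use the usual derived functors: tensor product with objects of $\D^b(X)$,
global sections $\pi_*\colon\D_X\to\D$, and fibres $E\mapsto E|_x\in\D$.
There is a complex $\sHom(E,E')\in\D^b(X)$ with
\[
 \Hom(G,\sHom(E,E'))=\Hom(E\otimes G,E'),\qquad \sHom(E,E')|_x=\RHom(E|_x,E'|_x).
\]
In particular, an object whose fibres all vanish is zero.
For a point $x$ of a curve $C$, put $j_xF=F\boxtimes\cO_x$.
Then $\pi_*j_x=\mathrm{id}$, $E\otimes\cO_x\cong j_x(E|_x)$ and
\begin{equation}\label{eq:adj}
 \Hom(E,j_xF)\cong\Hom(E|_x,F),\qquad \Hom(j_xF,E)\cong\Hom(F,E|_x[-1]).
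\end{equation}

For $E\in\D_C$, define
\[
 \chi(E)=v(\pi_*E),\qquad r(E)=v(E|_x).
\]
The map $L\mapsto\chi(E\otimes L)-\chi(E)$ is a homomorphism $\Pic C\to\Lambda$ with value $v(E|_x)$ at $\cO(x)$.
It kills the divisible group $\Pic^0C$. So $r(E)$ does not depend on $x$, and
\begin{equation}\label{eq:RR}
 \chi(E\otimes L)=\chi(E)+\deg L\cdot r(E).
\end{equation}
We always take $\Stab(\D_C)$ with respect to the surjection $(\chi,r)\colon\K(\D_C)\to\Lambda\oplus\Lambda$.
For a product of $m$ curves we iterate, and get the lattice $\Lambda^{\oplus2^m}$, as in \cite{LMPSZ}.
The class of $E$ is then the list of coefficients of the multi-affine polynomial
\begin{equation}\label{eq:p}
 p_E(n_1,\dots,n_m)=v\big(\pi_*(E\otimes(L_1\boxtimes\dots\boxtimes L_m))\big),\qquad n_j=\deg L_j.
\end{equation}

We will induce t-structures by the following result of Polishchuk.

\begin{theorem}[{\cite[Theorem~2.1.2]{P}}]\label{thm:P}
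Let $\Phi\colon\widetilde\D_1\to\widetilde\D_2$ be an exact, coproduct preserving functor between
triangulated categories with small coproducts, with a left adjoint $\Psi$.
Let $\D_i\subset\widetilde\D_i$ be essentially small full triangulated subcategories with
$\Psi(\D_2)\subset\D_1=\Phi^{-1}(\D_2)$, such that $\Phi$ kills no non-zero object of $\D_1$.
If $\Phi\Psi$ is right t-exact for a t-structure $(\D_2^{\le0},\D_2^{\ge0})$,
then $(\Phi^{-1}\D_2^{\le0},\Phi^{-1}\D_2^{\ge0})$ is a t-structure on $\D_1$.
\end{theorem}

\subsection{Dynkin quivers and Calabi-Yau categories}
Let $Q$ be a Dynkin quiver and $\D(Q)=\per\kk Q$.
Then $\D(Q)_X$ is the bounded derived category of representations of $Q$ in coherent sheaves on $X$.
For $N\ge2$, let $\D(\Gamma_NQ)$ be the finite dimensional derived category of the Calabi-Yau-$N$ Ginzburg algebra.
It equals $\per\REnd(S)$, where $S$ is the sum of the simple modules, so \S~\ref{sec:coef} applies to it.
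In both cases $\Lambda$ is the Grothendieck group $\mathbb{Z}^{Q_0}$.
Let $\Stab^\circ(\Gamma_NQ)$ be the component that contains the canonical heart,
and let $\Br_Q$ be the Artin braid group of $Q$.

\begin{theorem}[\cite{Q,QW}]\label{thm:QW}
The spaces $\Stab(\D(Q))$ and $\Stab^\circ(\Gamma_NQ)$ are contractible.
Their hearts have finite length and finitely many torsion pairs.
The spherical twists in the simples define a free action of $\Br_Q$ on $\Stab^\circ(\Gamma_NQ)$,
and the quotient map is a covering.
\end{theorem}

\section{Discs of stability conditions}\label{sec:discs}
In this section $\D$ is any triangulated category.
Fix $\sigma=(Z,\cP)\in\Stab(\D)$ and $V\in\Hom(\Lambda,\CC)$, and put $Z_\lambda=Z+\lambda V$.

\begin{lemma}\label{lem:lift}
Let $\Delta\subset\CC$ be an open disc or an open half-plane whose closure contains $0$.
Suppose that $\lambda\mapsto Z_\lambda(E)$ has no zero in $\Delta$ for every $\sigma$-semistable $E$.
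Then the family $Z_\lambda$, $\lambda\in\Delta\cup\{0\}$, has a lift $\sigma_\lambda$ with $\sigma_0=\sigma$.
Moreover, $\lambda\mapsto Z_\lambda(E)$ has no zero in $\Delta$ whenever $E$ is semistable for some member of the lift.
\end{lemma}
\begin{proof}
Write $\Delta=\{\alpha|\lambda|^2+2\Re(\beta\lambda)+\gamma<0\}$ with $\alpha\ge0\ge\gamma$, and put
\[
 q=\alpha|Z|^2-2\Re(\beta Z\overline V)+\gamma|V|^2 .
\]
Then $q(u)<0$ if and only if $V(u)\ne0$ and $-Z(u)/V(u)\in\Delta$.
So $q\ge0$ on $\sigma$-semistable classes.

Let $q_0$ be a support form for $\sigma$, and let $K\subset\Delta\cup\{0\}$ be compact and convex with $0\in K$.
Consider the compact set of pairs $(\lambda,u)$ with $\lambda\in K$, $\|u\|=1$ and $Z_\lambda(u)=0$.
On it $q(u)\le0$, and equality forces $Z(u)=0$, hence $q_0(u)<0$.
Thus $q+\epsilon q_0$ is negative on this set for all small $\epsilon>0$.
By Theorem~\ref{thm:def}, the family lifts over $K$, with $q+\epsilon q_0$ as a common support form.
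Now let $\epsilon\to0$ and exhaust $\Delta\cup\{0\}$ by such sets $K$.
The resulting lift is continuous at $0$ too, since it agrees there with the local section through $\sigma$.
\end{proof}

In particular, if $\|V\|_\sigma\le1$, then $Z_\lambda$ lifts over $\DD$,
and $|V(E)|\le|Z(E)|$ for every $E$ that is semistable somewhere in the lift.

\begin{lemma}\label{lem:reg}
Let $\sigma_t$ be a lift of $Z_t$ over a real interval, and let $E\neq0$.
Then $m(t)=m_{\sigma_t}(E)$ is $C^1$ and convex.
On a small interval on either side of any point, we have $m(t)=\sum_j|Z_t(u_j)|$,
and $\varphi^\pm_{\sigma_t}(E)$ is a phase of $Z_t(u^\pm)$.
Here $u_j$ and $u^\pm$ are fixed classes on which $Z_t$ does not vanish,
and each is semistable for some member of the lift.
\end{lemma}
\begin{proof}
Let $A_k$ be the HN factors of $E$ at $t_0$, with phases $\varphi_k$.
For $t$ near $t_0$, the HN phases of $A_k$ are near $\varphi_k$.
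So the HN factors of $E$ at $t$ are those of the $A_k$.
Their classes and their number range over finite sets,
because the mass is locally bounded and the support property is locally uniform.
A class $u$ that occurs in $A_k$ for $t$ arbitrarily near $t_0$ has $Z_{t_0}(u)\in\RR_{>0}e^{\ii\pi\varphi_k}$.
After shrinking the neighbourhood, only such classes occur.

Thus $m(t)$ agrees at each $t$ with one of finitely many convex analytic functions $\sum_j|Z_t(u_j)|$.
At $t_0$, they all have the value $m(t_0)$ and the derivative
\begin{equation}\label{eq:der}
 \sum_k\Re\big(e^{-\ii\pi\varphi_k}V(A_k)\big).
\end{equation}
Distinct ones do not meet in a punctured neighbourhood of $t_0$.
By continuity, $m$ equals one of them on each side of $t_0$.
Hence $m$ is $C^1$ and convex. The same selection argument applies to $\varphi^\pm$.
\end{proof}

\begin{corollary}\label{cor:dist}
If $\kappa=\|V\|_\sigma\le1/2$, then the lift of $Z_t$, $0\le t\le1$, from $\sigma$ satisfies $d(\sigma_0,\sigma_1)\le\kappa$.
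\end{corollary}
\begin{proof}
By Lemma~\ref{lem:lift}, all semistable classes along the lift satisfy $|V|\le\kappa|Z|\le2\kappa|Z_t|$.
So their phases move with speed at most $2\kappa/\pi$. Apply Lemma~\ref{lem:reg}.
\end{proof}

Objects that are null for a support form meet no walls \cite[Appendix~A]{BMS}.
We need a quantitative version of this fact.

\begin{proposition}\label{pp:mass}
Suppose that $\|V\|_\sigma\le1$, and let $\sigma_\lambda$, $\lambda\in\DD$, be the lift through $\sigma$.
If $E$ is $\sigma$-semistable, then
\begin{equation}\label{eq:mass}
 m_{\sigma_\lambda}(E)^2\le|Z_\lambda(E)|^2+|\lambda|^2\big(|Z(E)|^2-|V(E)|^2\big).
\end{equation}
If moreover $|V(E)|=|Z(E)|$, then $E$ is semistable for every $\sigma_\lambda$.
\end{proposition}
\begin{proof}
Multiplying $V$ by a scalar of modulus one, we may assume that $\lambda=\tanh s$ with $s\ge0$.
Put $y(s)=\cosh s\cdot m_{\sigma_{\tanh s}}(E)$.
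By Lemmas~\ref{lem:lift} and~\ref{lem:reg}, $y$ is $C^1$, and piecewise it is a sum of positive functions
\[
 y_j=|a_j\cosh s+b_j\sinh s|,\qquad |b_j|\le|a_j|.
\]
We have $(y_j^2)''=4y_j^2-2(|a_j|^2-|b_j|^2)\le4y_j^2$, that is, $y_j''\le2y_j-(y_j')^2/y_j$.
By the Cauchy-Schwarz inequality, $\sum_j(y_j')^2/y_j\ge(y')^2/y$.
Therefore $g=y^2$ satisfies $g''\le4g$ piecewise. As $g$ is $C^1$,
\[
 g(s)-g(0)\cosh2s-\tfrac12g'(0)\sinh2s=\tfrac12\int_0^s(g''-4g)(t)\sinh2(s-t)\,dt\le0 .
\]
By \eqref{eq:der}, $g(0)=|Z(E)|^2$ and $g'(0)=2\Re(V(E)\overline{Z(E)})$.
Dividing by $\cosh^2s$, we get
\[
 m_{\sigma_\lambda}(E)^2\le(1+\lambda^2)|Z(E)|^2+2\lambda\Re\big(V(E)\overline{Z(E)}\big),
\]
which is \eqref{eq:mass}.

If $|V(E)|=|Z(E)|$, then $m_{\sigma_\lambda}(E)=|Z_\lambda(E)|$.
So the continuous function $\varphi^+_{\sigma_\lambda}(E)-\varphi^-_{\sigma_\lambda}(E)$ takes even integer values.
It vanishes at $\lambda=0$, hence everywhere.
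\end{proof}

\begin{theorem}\label{thm:radius}
\leavevmode
\begin{enumerate}
\item Suppose that $\|V\|_\sigma\le1$ and that $V(E_k)/Z(E_k)\to-1$ for some $\sigma$-semistable objects $E_k$.
Then the segment $Z_t$, $0\le t\le1$, has no lift starting at $\sigma$.
\item The family $Z_\lambda$, $\lambda\in\DD$, has a lift with $\sigma_0=\sigma$ if and only if $\|V\|_\sigma\le1$.
It has such a lift over $\overline\DD$ if and only if $\|V\|_\sigma<1$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that the lift in $1^\circ$ exists. By continuity, \eqref{eq:mass} holds at $\lambda=1$,
so $m_{\sigma_1}(E_k)/|Z(E_k)|\to0$.
This contradicts $|Z(E_k)|\le\|Z\|_{\sigma_1}m_{\sigma_1}(E_k)$.

In $2^\circ$, sufficiency follows from Lemma~\ref{lem:lift}.
For necessity, let $\kappa=\|V\|_\sigma>0$.
There is a number $\lambda_0$ of modulus $1/\kappa$ such that $\lambda_0V$ satisfies the hypothesis of $1^\circ$.
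So the family does not lift over the segment $[0,\lambda_0]$.
\end{proof}

\begin{corollary}\label{cor:Schwarz}
Let $f\colon\Stab(\D)\to\Stab(\D')$ be continuous, with $Z_{f(\tau)}=\ell(Z_\tau)$ for a $\CC$-linear map $\ell$.
Then $\|\ell(W)\|_{f(\tau)}\le\|W\|_\tau$ for all $\tau$ and $W$.
\end{corollary}
\begin{proof}
The map $f$ sends a lift of $Z_\tau+\lambda W$ to a lift of $Z_{f(\tau)}+\lambda\,\ell(W)$.
\end{proof}

\section{Restriction to fibres}\label{sec:res}
We return to $\D=\per R$, and fix a curve $C$.
For varieties, analogues of Lemma~\ref{lem:fibre}~$3^\circ$ and Proposition~\ref{pp:res}
are in \cite{LMPSZ} (see also \cite{FLZ,DV,HR}).
We give direct proofs, since $R$ need not be smooth.

\begin{definition}
A stability condition $\sigma\in\Stab(\D_C)$ \emph{lies over} $\tau\in\Stab(\D)$ if
$Z_\sigma(j_xF)=Z_\tau(F)$ and $j_x\cP_\tau(\psi)\subset\cP_\sigma(\psi)$
for all $x\in C$, $F\in\D$ and $\psi\in\RR$.
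\end{definition}

In this case $j_x$ preserves HN filtrations, so $\sigma$ determines $\tau$.

\begin{lemma}\label{lem:fibre}
Let $\sigma$ lie over $\tau$.
\begin{enumerate}
\item If $E\in\cP_\sigma[a,b]$, then $E|_x\in\cP_\tau[a,b+1]$ for all $x$.
\item If $E|_x\in\cP_\tau[a,b]$ for all $x$, then $E\in\cP_\sigma[a-1,b]$.
\item If $\sigma'$ also lies over $\tau$ and $Z_{\sigma'}=Z_\sigma$, then $\sigma'=\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F\in\cP_\tau(\psi)$ and $E\in\cP_\sigma[a,b]$.
By \eqref{eq:adj}, $\Hom(E|_x,F)=0$ for $\psi<a$ and $\Hom(F,E|_x)=0$ for $\psi>b+1$. This is $1^\circ$.

If all fibres of $\sHom(G,G')$ lie in positive degrees, then so does the complex itself, and $\Hom(G,G')=0$.
Let $E$ be as in $2^\circ$ and $G\in\cP_\sigma(\varphi)$.
By $1^\circ$, we get $\Hom(G,E)=0$ for $\varphi>b$ and $\Hom(E,G)=0$ for $\varphi<a-1$. This is $2^\circ$.

In $3^\circ$, the first two parts give $\cP_\sigma(\varphi)\subset\cP_{\sigma'}[\varphi-1,\varphi+1]$.
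Apply Lemma~\ref{lem:equal}.
\end{proof}

\begin{lemma}\label{lem:flow}
Let $\sigma$ lie over $\tau$.
Then the family $Z_\sigma-\zeta\,Z_\tau\circ r$, $\zeta\in\HH\cup\{0\}$, has a lift through $\sigma$,
all of whose members lie over $\tau$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:fibre}~$1^\circ$, $\Im\big(Z_\tau(r(E))/Z_\sigma(E)\big)\ge0$ for semistable $E$.
So Lemma~\ref{lem:lift} gives the lift.

Fix $\zeta\in\HH$, and let $\sigma_t=(Z_t,\cP_t)$ be the member at $t\zeta$, for $t\ge0$.
The set of $t$ such that $\sigma_t$ lies over $\tau$ is closed.
It suffices to show that, with $t_0$, it contains an interval $[t_0,t_0+\delta]$.
Choose $\epsilon>0$ with $3\pi\epsilon<\min(\arg\zeta,\pi-\arg\zeta)$,
and choose $\delta$ such that $d(\sigma_t,\sigma_{t_0})<\epsilon$ on this interval.
Let $0\ne F\in\cP_\tau(\psi)$ and $f(t)=\varphi^+_{\sigma_t}(j_xF)$.

For $t\in(t_0,t_0+\delta]$, take the triangle $A\to j_xF\to B$ in which $A$ is the first HN factor for $\sigma_t$.
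Both $A$ and $B$ lie in $\cP_t[\psi-\epsilon,\psi+\epsilon]\subset\cP_{t_0}[\psi-2\epsilon,\psi+2\epsilon]$.
For $y\ne x$ we have $A|_y\cong B|_y[-1]$.
By Lemma~\ref{lem:fibre}~$1^\circ$, this object lies in $\cP_\tau[\psi-2\epsilon,\psi+2\epsilon]$.
Hence $\rho=Z_\tau(r(A))/Z_t(A)$ is zero or has $|\arg\rho|\le3\pi\epsilon$, and so $\Im(\zeta\rho)\ge0$.
For $t'<t$ close to $t$, the HN factors of $A$ are among those of $j_xF$, their phases are close to $f(t)$, and
\[
 Z_{t'}(A)=Z_t(A)\big(1+(t-t')\zeta\rho\big).
\]
Therefore $f(t')\ge f(t)$.

It follows that the continuous function $f$ is non-increasing on $[t_0,t_0+\delta]$.
So $j_xF\in\cP_t[\psi-\epsilon,\psi]$ there.
Its central charge is still $Z_\tau(F)$, which forces $j_xF\in\cP_t(\psi)$.
\end{proof}

\begin{proposition}\label{pp:res}
If $C$ has positive genus, then every $\sigma\in\Stab(\D_C)$ lies over some $\res(\sigma)\in\Stab(\D)$.
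The map $\res$ is continuous.
\end{proposition}
\begin{proof}
Call $G\in\D_C$ \emph{torsion} if $G|_y=0$ for all but finitely many $y$.
Then $G\otimes L\cong G$ for every line bundle $L$, because $L$ is given by a divisor that avoids these points.

\emph{Step 1: a test for torsion.}
Fix $0\ne\eta\in H^1(\cO_C)$. It gives a natural transformation $\eta_G\colon G\to G[1]$,
which vanishes on the objects $j_xF$.
We claim that $\eta_G\ne0$ if $G$ is not torsion.
Indeed, the sheaf of algebras $\mathcal E=H^0\sHom(G,G)$ then has positive rank.
A complex on a curve is the sum of its shifted cohomology sheaves, so there is a projection $\sHom(G,G)\to\mathcal E$.
Follow it by the trace of left multiplication on the locally free quotient of $\mathcal E$,
divided by the rank.
The result is a left inverse of the unit $\cO_C\to\sHom(G,G)$.
As $\eta_G$ is the image of $\eta$ under the unit, the claim follows.

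\emph{Step 2: restriction to one fibre.}
Let $E=j_xF\neq0$, and take the triangle $A\to E\to B$ in which $A$ is the first HN factor.
Then $\Hom(A,B)=\Hom(A,B[-1])=0$.
As $\eta_E=0$, the map $\eta_A$ factors through $B\to A[1]$, so it is zero.
Thus $A$ and $B$ are torsion.

Consider the natural map $e_G\colon G(-x)\to G$, whose cone is $j_x(G|_x)$.
As $e_E=0$, the map $e_A$ factors through a map $A(-x)\to B[-1]$, and $e_B$ through a map $A(-x)[1]\to B$.
Since $A(-x)\cong A$, both are zero.
So for $G=A$ and $G=B$ we have $G\oplus G[1]\cong j_x(G|_x)$.
Put $G'=j_x\pi_*G$. As $\pi_*j_x=\mathrm{id}$, we get $G'\oplus G'[1]\cong G\oplus G[1]$.
Hence $\varphi^\pm_\sigma(G')=\varphi^\pm_\sigma(G)$, or both objects are zero.
Applying $j_x\pi_*$ to our triangle gives $A'\to E\to B'$.
By uniqueness of HN filtrations, $A'\cong A$ and $B'\cong B$.

By induction on the number of HN factors, $F$ has a filtration that $j_x$ maps to the HN filtration of $j_xF$.
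As $j_x$ is faithful, the categories $\cP_x(\psi)=\{F\mid j_xF\in\cP_\sigma(\psi)\}$ form a slicing.
With the central charge $Z_\sigma\circ j_x$, it inherits the support property.

\emph{Step 3: independence of the point.}
Let $F\in\cP_x(\psi)$ and $y\in C$.
Choose $l>0$ such that $lx$ is linearly equivalent to an effective divisor $\Sigma$ containing $y$.
Let $\theta\notin(\psi-1,\psi)$, so that $h_\theta(j_xF)=0$ in \eqref{eq:h}.
The object $F\boxtimes\cO(n\Sigma)\cong F\boxtimes\cO(nlx)$ is an iterated extension of $F\boxtimes\cO$ and copies of $j_xF$.
Hence
\[
 h_\theta(F\boxtimes\cO_{n\Sigma})\le h_\theta(F\boxtimes\cO)+h_\theta(F\boxtimes\cO[1])
\]
for all $n\ge1$.
On the other hand, $F\boxtimes\cO_{n\Sigma}$ has a summand $F\boxtimes\cO_{ky}$ with $k\ge n$.
Its HN factors are the objects $F_i\boxtimes\cO_{ky}$, where the $F_i$ are the HN factors of $F$ for $\cP_y$.
So the left side is at least $n\,h_\theta(j_yF)$.
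Thus $h_\theta(j_yF)=0$ for all $\theta\notin(\psi-1,\psi)$, which means that $F\in\cP_y(\psi)$.

So $\cP_x$ is independent of $x$, and defines $\res(\sigma)$.
Continuity follows from $d(\res\sigma,\res\sigma')\le d(\sigma,\sigma')$.
\end{proof}

Consequently, $\res$ is constant on any connected family in which $Z_\sigma\circ j_x$ is constant.

\section{Product stability conditions}\label{sec:prod}
For $W\in\Hom(\Lambda,\CC)$ and $z\in\CC$, define a central charge on $\D_C$ by
\[
 W^{(z)}=W\circ\chi-z\,W\circ r .
\]
Write $s_z(\tau)$ for the stability condition over $\tau$ with central charge $Z_\tau^{(z)}$, when there is one.
It is unique by Lemma~\ref{lem:fibre}.
Uniqueness and \eqref{eq:RR} give
\begin{equation}\label{eq:twist}
 s_z(\tau)\otimes L=s_{z+\deg L}(\tau).
\end{equation}
These central charges are the ones used by Liu \cite{Liu}.
We need $s_z(\tau)$ for every $\D$ and every $\tau$, with the support property on all of $\Lambda\oplus\Lambda$.
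First we record the estimate that existence implies.

\begin{lemma}\label{lem:norm}
Let $z\in\HH$, and suppose that $s_z$ is defined and continuous on $\Stab(\D)$. Then
\[
 \|W^{(z)}\|_{s_z(\tau)}\le\|W\|_\tau,\qquad
 \|W^{(\bar z)}\|_{s_z(\tau)}\le\|W\|_\tau,\qquad
 \|W\circ r\|_{s_z(\tau)}\le\frac{\|W\|_\tau}{\Im z}.
\]
\end{lemma}
\begin{proof}
The first inequality is Corollary~\ref{cor:Schwarz}.
The second follows because $W^{(\bar z)}$ is the complex conjugate of $\overline W{}^{(z)}$,
and conjugation preserves norms.
For the third, use $W^{(\bar z)}-W^{(z)}=2\ii\Im z\cdot W\circ r$.
\end{proof}

\subsection{The projective line}
\begin{proposition}\label{pp:P1}
For $C=\PP^1$, the stability condition $s_z(\tau)$ exists for all $(z,\tau)\in\HH\times\Stab(\D)$
and is continuous in $(z,\tau)$.
\end{proposition}
\begin{proof}
We first construct $s_{1/2}(\tau)$ by gluing, in the manner of \cite{CP}.
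Every $E\in\D_{\PP^1}$ is the cone of a map $b\boxtimes\cO(-1)\to a\boxtimes\cO$,
where $a=\pi_*E$ and $b=\pi_*(E(-1))$.
Such a map is a pair of maps $b\to a$.
Let $\cP(\varphi)$ consist of those $E$ with $a,b\in\cP_\tau(\varphi)$.

There are no maps of negative degree among $\cO$ and $\cO(-1)[1]$.
So there are no maps from $\cP(\varphi)$ to $\cP(\varphi')$ when $\varphi>\varphi'$.
Given $E\neq0$, let $\varphi=\varphi_\tau^+(a\oplus b)$,
and let $a_1\to a$ and $b_1\to b$ be the parts of phase $\varphi$.
The two maps $b\to a$ induce maps $b_1\to a_1$.
The $3\times3$ lemma gives a triangle $E_1\to E\to E'$, where $E_1\in\cP(\varphi)$
and $E'$ is built from the cones of $a_1\to a$ and $b_1\to b$.
By induction, $E$ has an HN filtration.

We have $\chi(E)=v(a)$ and $r(E)=v(a)-v(b)$, so $Z_\tau^{(1/2)}(E)=\frac12(Z_\tau(a)+Z_\tau(b))$.
This is compatible with $\cP$ and has the support property.
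For $E=j_xF$ we have $a\cong b\cong F$, so the result lies over $\tau$.
It is continuous in $\tau$, since $\varphi^\pm(E)=\varphi^\pm_\tau(a\oplus b)$.
Now apply Lemma~\ref{lem:flow} with $\zeta=z-1/2$, and the continuous dependence of lifts.
\end{proof}

\subsection{Curves of positive genus}
We pass to other curves by restriction from an ambient space at large volume.
This use of Theorem~\ref{thm:P} is due to C.~Li \cite{Li}; see also \cite{CF}.

\begin{theorem}\label{thm:prod}
Let $C$ have positive genus.
Then $s_z(\tau)$ exists for all $(z,\tau)\in\HH\times\Stab(\D)$ and is continuous in $(z,\tau)$.
\end{theorem}
\begin{proof}
Choose a closed embedding $\iota\colon C\to Y=(\PP^1)^k$.
For $\mathbf z\in\HH^k$, apply Proposition~\ref{pp:P1} $k$ times to obtain
\[
 \sigma_{\mathbf z}=s_{z_k}\circ\dots\circ s_{z_1}(\tau)\in\Stab(\D_Y).
\]
Its central charge is $E\mapsto Z_\tau(p_E(-\mathbf z))$, with $p_E$ as in \eqref{eq:p}.
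By induction on $k$ and Lemma~\ref{lem:fibre}~$3^\circ$,
we have $\sigma_{\mathbf z}\otimes\cO(\mathbf n)=\sigma_{\mathbf z+\mathbf n}$ for $\mathbf n\in\mathbb Z^k$.

The central charge is affine in $z_j$, and its derivative has norm at most $1/\Im z_j$.
This follows from the third inequality of Lemma~\ref{lem:norm} at the $j$-th step, and the first one at the later steps.
Let $\sigma=\sigma_{(\ii T,\dots,\ii T)}$ with $T\ge2$. By Corollary~\ref{cor:dist},
\begin{equation}\label{eq:small}
 d(\sigma,\sigma\otimes\cO(\mathbf n))\le\frac1T\sum_j|n_j| .
\end{equation}

Resolve the ideal sheaf $\mathcal I$ of $C$ by finite sums of line bundles, and truncate after more than $k$ steps.
This exhibits $\mathcal I$ as a summand of a bounded complex of such sums, placed in degrees $\le0$.
Choose $T$, independently of $\tau$, so that the bound \eqref{eq:small} is at most $1$ for all line bundles that occur.
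Then tensoring with $\mathcal I[1]$ preserves every $\cP_\sigma(\varphi,\infty)$.
Hence so does $\iota_*\iota^*=-\otimes\iota_*\cO_C$.

We apply Theorem~\ref{thm:P} to $\Phi=\iota_*\colon\widetilde\D_C\to\widetilde\D_Y$ and $\Psi=\iota^*$.
It remains to check that $\iota_*E\in\D_Y$ implies $E\in\D_C$.
By the projection formula, $\pi_*(E\otimes G)\in\D$ when $G$ is restricted from $\D^b(Y)$.
Such objects generate $\D^b(C)$, so this holds for all $G\in\D^b(C)$.
The diagonal of $C\times C$ lies in the thick subcategory generated by the objects $G\boxtimes G'$.
So $E$ lies in the one generated by the objects $\pi_*(E\otimes G)\boxtimes G'$, and hence in $\D_C$.

Thus every t-structure $\cP_\sigma(\varphi,\infty)$ pulls back to $\D_C$.
Truncating $E$ between the HN phases of $\iota_*E$, we see that the categories
$\{E\mid\iota_*E\in\cP_\sigma(\varphi)\}$ form a slicing.
Let $d_j$ be the degree of the $j$-th projection $C\to\PP^1$. Then
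\[
 p_{\iota_*E}(\mathbf n)=\chi(E)+\Big(\sum_jd_jn_j\Big)r(E).
\]
So the class of $\iota_*E$ determines that of $E$, and the support property is inherited.
The central charge is $Z_\tau^{(z_0)}$, where $z_0=\ii T\sum d_j$.
If $F\in\cP_\tau(\psi)$, then $\iota_*j_xF=F\boxtimes\cO_{\iota(x)}$ lies in $\cP_\sigma(\psi)$.
We have therefore constructed $s_{z_0}(\tau)$.
It is continuous in $\tau$, because $\iota_*$ preserves HN filtrations.

By Lemma~\ref{lem:norm}, $|Z_\tau^{(\bar z_0)}(E)|\le|Z_\tau^{(z_0)}(E)|$ for $s_{z_0}(\tau)$-semistable $E$.
This says that $z\mapsto Z_\tau^{(z)}(E)$ has no zero in $\HH$.
By Lemma~\ref{lem:lift}, the family $Z_\tau^{(z)}$ lifts over $\HH$, and the lift varies continuously with $\tau$.
It lies over $\tau$ by Proposition~\ref{pp:res}.
\end{proof}

\subsection{Exterior products}
The following objects will cut out the boundary of $\Stab(\D_C)$.
For a product of two elliptic curves, compare \cite{Fan}.

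\begin{proposition}\label{pp:box}
Let $C$ have positive genus, let $F$ be $\tau$-stable and let $\cV$ be a semistable vector bundle on $C$.
Then $E=F\boxtimes\cV$ is $s_z(\tau)$-semistable for all $z\in\HH$.
\end{proposition}
\begin{proof}
Write $Z=Z_\tau$, and let $\psi$ be the phase of $F$.
Put $w=\chi(\cV)/\rank\cV$, where $\chi(\cV)$ is the Euler characteristic, and put $M=|Z(r(E))|$.
Then $Z^{(z)}(E)=(w-z)Z(r(E))$. Let $m_z$ be the mass of $E$ for $s_z(\tau)$.

\emph{Step 1: the mass at large volume.}
The objects $E(\pm nx)$ differ from $E$ by $n$ shifted copies of $j_x(E|_x)$, each of mass $M$.
By \eqref{eq:twist} and the triangle inequality, $m_{w\pm n+\ii}\le m_{w+\ii}+nM$.
Rescale $s_z(\tau)$ by the $\CC$-action so that its central charge becomes
\[
 \frac{Z^{(z)}}{w-z}=Z\circ r+u\,Z^{(w)},\qquad u=\frac1{w-z}\in\HH .
\]
By Lemma~\ref{lem:reg}, $m_z/|w-z|$ is a convex function of $u$.
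In this coordinate, the midpoint of $z=w+n+\ii$ and $z=w-n+\ii$ is $z=w+\ii T$, where $T=n^2+1$. Hence
\begin{equation}\label{eq:vol}
 m_{w+\ii T}/T\le M+o(1)\qquad(n\to\infty).
\end{equation}

\emph{Step 2: semistability at large volume.}
Let $\sigma=s_{w+\ii T}(\tau)$. By Lemma~\ref{lem:fibre}~$2^\circ$, there is a triangle $A\to E\to B$ with
\[
 A\in\cP_\sigma(\psi-\tfrac12,\psi],\qquad B\in\cP_\sigma[\psi-1,\psi-\tfrac12].
\]
By Lemma~\ref{lem:fibre}~$1^\circ$, the phases of $A|_x$ exceed $\psi-\frac12$ and those of $B|_x$ are at most $\psi+\frac12$.
As $E|_x\in\cP_\tau(\psi)$, the triangle of fibres improves this to
\begin{equation}\label{eq:AB}
 A|_x\in\cP_\tau(\psi-\tfrac12,\psi],\qquad B|_x\in\cP_\tau[\psi,\psi+\tfrac12].
\end{equation}
By Lemma~\ref{lem:norm} and \eqref{eq:vol}, every $W$ satisfies
\[
 |W(r(A))|+|W(r(B))|\le\|W\|_\tau\,(M+o(1)).
\]
So $r(A)$ and $r(B)$ stay in a finite set as $n\to\infty$.
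Taking $W=Z$, we find that $|Z(r(A))|+|Z(r(B))|=M$ for large $n$. Fix such an $n$.
Then $Z(r(A))$ and $Z(r(B))$ are non-negative multiples of $e^{\ii\pi\psi}$.
By \eqref{eq:AB}, all fibres of $A$ and $B$ lie in $\cP_\tau(\psi)$.

So $A|_x$ is a subobject of $E|_x=F^{\oplus\rank\cV}$ in $\cP_\tau(\psi)$.
Hence $A|_x\cong F^{\oplus a}$, with $a$ independent of $x$.
The fibres of $\sHom(F\boxtimes\cO,A)$ then have cohomology of constant dimension, in degrees $\ge0$.
Therefore $\cV'=H^0\sHom(F\boxtimes\cO,A)$ is a vector bundle with fibres $\Hom(F,A|_x)$.
As $\Hom(F,F)=\kk$, it is a subbundle of rank $a$ of $\cV=H^0\sHom(F\boxtimes\cO,E)$.
The evaluation map $F\boxtimes\cV'\to A$ is an isomorphism, since it is one on every fibre. Thus
\[
 Z_\sigma(A)=\big(\chi(\cV')-aw-\ii aT\big)Z(F),
\]
and $\chi(\cV')\le aw$ because $\cV$ is semistable.
If $a>0$, this number has phase in $(\psi-1,\psi-\frac12]$ modulo $2$, contrary to the choice of $A$.
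So $A=0$ and $E\in\cP_\sigma[\psi-1,\psi-\frac12]$.
As $Z_\sigma(E)$ has phase $\psi-\frac12$, the object $E$ is $\sigma$-semistable.

\emph{Step 3: arbitrary $z$.}
Put $z_0=w+\ii T$ and $V=Z^{(\bar z_0)}$.
Then $\|V\|_\sigma\le1$ by Lemma~\ref{lem:norm}, and $|V(E)|=|Z_\sigma(E)|$.
By Proposition~\ref{pp:mass}, $E$ is semistable along the lift of
\[
 Z^{(z_0)}+\lambda V=(1+\lambda)Z^{(z)},\qquad z=\frac{z_0+\lambda\bar z_0}{1+\lambda},\quad\lambda\in\DD .
\]
Up to the $\CC$-action, this lift is the family $s_z(\tau)$, and $z$ runs through $\HH$.
\end{proof}

\section{A polydisc formula}\label{sec:formula}
Define the unit ball bundle
\[
 \Ball(\D)=\{(\tau,W)\in\Stab(\D)\times\Hom(\Lambda,\CC)\mid\|W\|_\tau<1\}.
\]
It is open. Indeed, if $\|W\|_\tau<\kappa<1$, then $\kappa^2|Z_\tau|^2-|W|^2-\epsilon\|\cdot\|^2$
is a support form for $\tau$ when $\epsilon>0$ is small.
By Theorem~\ref{thm:def} it is one for all nearby $\tau'$, which gives $\|W'\|_{\tau'}<1$ near $(\tau,W)$.

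\begin{theorem}\label{thm:ball}
Let $\D$ be the perfect derived category of a proper dg algebra, and let $C$ be a curve of positive genus.
There is a biholomorphism
\[
 \Theta\colon\Ball(\D)\longrightarrow\Stab(\D_C)
\]
such that $\Theta(\tau,0)=s_\ii(\tau)$ and $\Theta(\tau,W)$ has central charge $Z_\tau^{(\ii)}+W^{(-\ii)}$.
\end{theorem}
\begin{proof}
Let $(\tau,W)\in\Ball(\D)$. By Theorem~\ref{thm:prod} and Lemma~\ref{lem:norm}, $\|W^{(-\ii)}\|_{s_\ii(\tau)}<1$.
So the segment $Z_\tau^{(\ii)}+tW^{(-\ii)}$, $0\le t\le1$, lifts from $s_\ii(\tau)$.
Let $\Theta(\tau,W)$ be its end point.
The map $\Theta$ is continuous and covers the linear isomorphism $(Z,W)\mapsto Z^{(\ii)}+W^{(-\ii)}$.
So it is a local biholomorphism.
It is injective, because lifting the segment backwards recovers $s_\ii(\tau)$, and hence $\tau$.
We show that its image is closed and meets every component.

\emph{The image is closed.}
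Let $\sigma$ be in the closure, and write $Z_\sigma=Z^{(\ii)}+W^{(-\ii)}$.
We claim that every $\sigma$-semistable $E$ satisfies
\begin{equation}\label{eq:half}
 |W^{(-\ii)}(E)|\le|Z^{(\ii)}(E)|,\qquad\text{equivalently}\qquad
 \Re\frac{W^{(-\ii)}(E)}{Z_\sigma(E)}\le\frac12 .
\end{equation}
At points of the image, this holds by Lemma~\ref{lem:lift}.
Let $\sigma'\to\sigma$ in the image.
At $\sigma'$, the ratio in \eqref{eq:half} for $E$ is a weighted sum of the ratios for its HN factors.
These ratios are bounded and have real part at most $\frac12$.
The weights have sum $1$, and their arguments tend to $0$. The claim follows.

By \eqref{eq:half}, $Z^{(\ii)}(E)+\lambda W^{(-\ii)}(E)$ has no zero in $\DD$.
Apply Lemma~\ref{lem:lift} at the boundary point $\lambda=1$.
We get a lift $\sigma_\lambda$ over $\DD\cup\{1\}$ with $\sigma_1=\sigma$.
Let $\tau=\res(\sigma_0)$. Then $Z_\tau=Z$, so $\sigma_0=s_\ii(\tau)$.
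The last part of Lemma~\ref{lem:lift}, applied to the objects $j_xF$, gives $\|W\|_\tau\le1$.

Suppose that $\|W\|_\tau=1$.
Choose $\tau$-stable objects $F_k$ such that $W(F_k)/Z(F_k)$ tends to a number of modulus one.
A curve of positive genus has semistable bundles of every rational slope.
If $\cV$ is semistable and $w=\chi(\cV)/\rank\cV$,
then $F_k\boxtimes\cV$ is $\sigma_0$-semistable by Proposition~\ref{pp:box}, and
\[
 \frac{W^{(-\ii)}(F_k\boxtimes\cV)}{Z^{(\ii)}(F_k\boxtimes\cV)}=\frac{w+\ii}{w-\ii}\cdot\frac{W(F_k)}{Z(F_k)} .
\]
The first factor takes a dense set of values in the unit circle.
So these ratios tend to $-1$ for suitable bundles $\cV_k$.
Also $\|W^{(-\ii)}\|_{\sigma_0}\le1$ by Lemma~\ref{lem:norm}.
By Theorem~\ref{thm:radius}~$1^\circ$, there is then no lift over $[0,1]$, a contradiction.
Hence $\|W\|_\tau<1$ and $\sigma=\Theta(\tau,W)$.

\emph{The image meets every component.}
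Let $\sigma\in\Stab(\D_C)$ and $\tau=\res(\sigma)$. Write $Z_\sigma=Z_\tau\circ\chi+U\circ r$, and take $t>\|U\|_\tau$.
Lemma~\ref{lem:flow} joins $\sigma$ to a stability condition $\sigma'$ over $\tau$
with central charge $Z_\tau^{(\ii t)}+U\circ r$.
By Lemma~\ref{lem:norm}, $\|U\circ r\|_{s_{\ii t}(\tau)}<1$.
So the segment from $Z_\tau^{(\ii t)}$ to $Z_{\sigma'}$ lifts from $s_{\ii t}(\tau)$.
Its end point lies over $\tau$ by Proposition~\ref{pp:res}, and so equals $\sigma'$ by Lemma~\ref{lem:fibre}~$3^\circ$.
Finally, the family $s_z(\tau)$ joins $s_{\ii t}(\tau)$ to $\Theta(\tau,0)$.
\end{proof}

Let $\Disc_m(\D)$ be the space of continuous maps $f\colon\overline\DD{}^m\to\Stab(\D)$
such that $Z_{f(\lambda)}$ is complex affine in each variable $\lambda_j$.
It carries the compact-open topology, and the $2^m$ coefficients of $Z_{f(\lambda)}$ are local coordinates.

\begin{theorem}\label{thm:poly}
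Let $\D$ be as above, and let $X$ be a product of $m$ curves of positive genus.
There is a biholomorphism, linear on central charges,
\[
 \Stab(\D_X)\cong\Disc_m(\D).
\]
It is equivariant for the autoequivalences of $\D$ that are given by dg bimodules and act on $\Lambda$.
In particular, $\Stab(\D_X)$ deformation retracts onto a copy of $\Stab(\D)$.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:radius}~$2^\circ$ and the continuous dependence of lifts,
sending $(\tau,W)$ to the lift of $Z_\tau+\lambda W$ identifies $\Ball(\D)$ with $\Disc_1(\D)$.
So the case $m=1$ is Theorem~\ref{thm:ball}.
For $X=X'\times C$, apply this case to $\D_{X'}$.
By induction, $\Stab(\D_X)$ is the space of closed affine discs in $\Disc_{m-1}(\D)$, which is $\Disc_m(\D)$.

An autoequivalence $\Phi$ as in the statement extends to $\D_C$,
and the extension commutes with $j_x$, $\pi_*$ and fibres.
Hence $\Phi(s_\ii(\tau))=s_\ii(\Phi\tau)$ by Lemma~\ref{lem:fibre}~$3^\circ$.
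As $\Phi$ sends lifted segments to lifted segments, $\Theta$ is equivariant.

The maps $f\mapsto(\lambda\mapsto f(t\lambda))$, $0\le t\le1$, retract $\Disc_m(\D)$ onto the constant maps.
\end{proof}

\section{Contractibility in the Dynkin case}\label{sec:Dynkin}
By Theorem~\ref{thm:poly}, the components of $\Stab(\D_X)$ correspond to those of $\Stab(\D)$.
Let $\Stab^\circ(\Gamma_NQ,X)$ be the component of $\Stab(\D(\Gamma_NQ)_X)$ that corresponds to $\Stab^\circ(\Gamma_NQ)$.
It is the only one, by the connectedness results of \cite{AMY} and, for $N=2$, of \cite{BDL}.

\begin{theorem}\label{thm:main}
Let $Q$ be a Dynkin quiver with $n$ vertices, let $N\ge2$,
and let $X$ be a product of $m\ge0$ curves of positive genus.
\begin{enumerate}
\item $\Stab(\D(Q)_X)$ and $\Stab^\circ(\Gamma_NQ,X)$ are contractible complex manifolds of dimension $2^mn$.
Up to biholomorphism, they depend on $X$ only through $m$.
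\item The twists in the simples, extended to $\D(\Gamma_NQ)_X$, define a free action of $\Br_Q$
on $\Stab^\circ(\Gamma_NQ,X)$. The quotient is a classifying space for $\Br_Q$.
\item If $m=1$, each of the two spaces consists of the pairs $(\tau,W)$, with $\tau$ in $\Stab(\D(Q))$
or $\Stab^\circ(\Gamma_NQ)$ respectively, such that
\[
 |W(F)|<|Z_\tau(F)|\qquad\text{for every $\tau$-stable object $F$.}
\]
For each $\tau$, this is a finite system of inequalities.
\end{enumerate}
\end{theorem}
\begin{proof}
Part $1^\circ$ follows from Theorems~\ref{thm:poly} and~\ref{thm:QW}.

The twists are given by dg bimodules, so they act on polydiscs by composition.
Hence they define an action of $\Br_Q$, and the map $f\mapsto f(0)$ to $\Stab^\circ(\Gamma_NQ)$ is equivariant.
By Theorem~\ref{thm:QW}, the action is free and its quotient map is a covering. With $1^\circ$, this gives $2^\circ$.

If two stable objects in the heart of $\tau$ generate the same torsion class,
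then each has a non-zero map to the other, so they are isomorphic.
By Theorem~\ref{thm:QW}, $\tau$ therefore has finitely many stable objects up to shift.
So the supremum defining $\|W\|_\tau$ is attained, and $3^\circ$ follows from Theorem~\ref{thm:ball}.
\end{proof}

\begin{example}
For type $A_1$ and $m=1$, we recover the space $\CC\times\DD$ of \cite{M}.
For type $A_2$, a point $\tau\in\Stab(\D(Q))$ has two or three stable objects up to shift.
Accordingly, the stability space of holomorphic triples fibres over $\Stab(\D(Q))$,
and each fibre is a bidisc or a bidisc cut by one more inequality.
\end{example}

\begin{remark}
Theorem~\ref{thm:poly} uses no finiteness property of hearts.
It applies equally to any acyclic quiver, to its Ginzburg categories, and to $\D^b(Y)$ for a smooth projective variety $Y$.
In the last case, it computes the stability space of $Y\times X$ for the lattice of \S~\ref{sec:coef},
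which may have smaller rank than the numerical Grothendieck group.
\end{remark}

\begin{remark}
The genus hypothesis in Theorem~\ref{thm:ball} is necessary.
Indeed, $\Stab(\PP^1)\cong\CC^2$ by \cite{O}, whereas $\Ball(\per\kk)\cong\CC\times\DD$.
Over $\PP^1$, some stability conditions do not restrict to the fibres,
and our argument does not decide whether $\Stab(\D(Q)_{\PP^1})$ is contractible for every Dynkin quiver.
\end{remark}

\end{document}
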